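# Realizing Type I ancient solutions as Navier–Stokes singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nontrivial backward discretely or rotated self-similar solution of the three-dimensional Navier–Stokes equations with a Type I bound is the asymptotic profile of a blowup from smooth compactly supported data. This holds in the whole space, on the torus and in every smooth bounded domain, with any prescribed smooth force, including zero. No spectral hypothesis is needed. Self-similarity is not needed either: the result holds almost everywhere for every scale-invariant probability measure on nonzero Type I ancient solutions.

It follows that if one interior Type I singularity exists, even a forced one, then unforced Type I blowup occurs for a dense set of finite-energy data in each of these domains. There are then also Leray–Hopf solutions with infinitely many singular times.

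## 1. Introduction

We study

$$\partial_t w-\Delta w+\operatorname{div}(w\otimes w)+\nabla\pi=f,\qquad \operatorname{div}w=0 \tag{NS}$$

in a *domain* $D$, meaning $\mathbb R^3$, $\mathbb T^3$, or a smooth bounded domain with the no-slip condition. A *force* is smooth and bounded in $L^2\cap L^\infty$, uniformly in time. We write $C^\infty_{c,\sigma}(D)$ for smooth compactly supported divergence-free fields, and $Q_\varrho=B_\varrho\times(-\varrho^2,0)$.

Fix $6<p<\infty$ and put

$$\beta=\frac12-\frac3{2p},\qquad \lambda=\frac\beta3 .$$

Let $\mathcal A_M$ be the set of unforced mild solutions $u$ on $\mathbb R^3\times(-\infty,0)$ with

$$\|u(t)\|_{L^p}\le M|t|^{-\beta}. \tag{1.1}$$

We give it the topology of locally uniform convergence. The analogous bound for an exponent in $(3,p)$ implies (1.1), so the restriction $p>6$ loses nothing. The pointwise Type I bound

$$|u(x,t)|\le \frac{C}{|x|+\sqrt{|t|}} \tag{1.2}$$

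also implies (1.1).

A point, translated to $(0,0)$, is a *Type I singular point* of $w$ if the following hold:

- On some $Q_\varrho$, $w$ is a continuous solution of (NS) with bounded $f$ and integrable pressure.
- $\|w(t)\|_{L^p(B_\varrho)}\le C|t|^{-\beta}$.
- $w$ is unbounded on every smaller cylinder.

### Previous results

Nečas–Růžička–Šverák [NRS] and Tsai [T] excluded Leray's self-similar solutions. Under (1.2), Chae–Wolf [CW] excluded discretely self-similar solutions with scaling factor near 1. Pineau–Vicol [PV] excluded rotated self-similar solutions whose angular speed is small or large in terms of $C$. Perelman's conjecture asserts the same for every speed.

In the opposite direction, Albritton–Barker [AB] showed that a nontrivial Type I ancient solution exists if and only if some suitable weak solution in a parabolic ball has a Type I singularity. Their singular solution is a blow-down limit, and is not shown to arise from smooth finite-energy data.

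In 2026 OpenAI [O] constructed a blowup with a smooth force, and Lei–Ren [LR] simplified the proof. That singularity is of Type II. According to [LR, §1.3], Alpöge and Buckmaster have announced an unforced Type I blowup from smooth data through a discretely self-similar profile. I know this announcement only through [LR], and no proof below uses it.

These results leave open which ancient solutions describe actual singularities, and whether the answer depends on the force or the domain.

### New results

Fix $0<r<1$ and $O\in O(3)$, and let

$$(\sigma u)(x,t)=r\,O^{\mathsf T}u(rOx,r^2t).$$

This is a homeomorphism of $\mathcal A_M$. Every rotated, discretely, or rotated discretely self-similar solution is a fixed point of some such $\sigma$.

**Theorem 1 (realization).** *Let $\mu$ be a $\sigma$-invariant Borel probability measure on $\mathcal A_M\setminus\{0\}$. The following holds for $\mu$-almost every $u$, and in particular for every nonzero fixed point of $\sigma$.*

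*Let $D$ be a domain, $f$ a force, $a\in C^\infty_{c,\sigma}(D)$ and $x_0\in D$. For every sufficiently small $T>0$ there is $w_0\in C^\infty_{c,\sigma}(D)$ with*

$$|w_0-a|\le CT^{-1/2}\,\mathbf 1_{B_{C\sqrt T}(x_0)}, \tag{1.3}$$

*where $C$ is independent of $T$, whose strong solution $w$ exists on $[0,T)$ and has a Type I singular point at $(x_0,T)$. Moreover,*

$$\big\|\sqrt T\,w\big(x_0+\sqrt T\,\cdot\,,\,T(1+t)\big)-u(t)\big\|_{L^p(\mathbb R^3)}\le |t|^{\lambda-\beta},\qquad -1<t<0. \tag{1.4}$$

*If $u$ satisfies (1.2), then $|w|\le C'/(|x-x_0|+\sqrt{T-t})$ near $(x_0,T)$.*

Here and below, functions on $D$ are extended by zero. The torus is identified with a fundamental cube centred at $x_0$.

**Theorem 2 (the force and the domain are irrelevant).** *The following are equivalent.*

1. *$\mathcal A_M\ne\{0\}$ for some $M$.*
2. *Some local solution of (NS), with some bounded $f$, has a Type I singular point.*
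3. *Some unforced solution with datum in $C^\infty_{c,\sigma}(\mathbb R^3)$ develops a Type I singular point.*
4. *For every domain and every force, the data in $C^\infty_{c,\sigma}(D)$ that develop a Type I singular point are dense in $L^2_\sigma(D)$.*

**Theorem 3 (repeated singularities).** *Suppose the statements in Theorem 2 hold. Let $D,f,a$ be as in Theorem 1, let $\varepsilon>0$, and let $(x_j)$ be any finite or infinite sequence in $D$.*

*Then there are times $\varepsilon>T_1>T_2>\dots>0$, a datum $w_0$ with $\|w_0-a\|_{L^2}\le\varepsilon$, and a Leray–Hopf solution with this datum and force $f$, for which every $(x_j,T_j)$ is a Type I singular point. If the sequence is finite, $w_0\in C^\infty_{c,\sigma}(D)$. If it is infinite, $T_j\to0$.*

Taking $(x_j)$ dense and $f=0$ gives a Leray–Hopf solution with singular points in every cylinder $B\times(0,\tau)$. By (1.3), the density in Theorem 2 holds in $L^q$ for $1<q<3$. It fails for $q=3$ and $f=0$ by small-data theory.

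**Scope.** This paper does not construct a nonzero element of $\mathcal A_M$, and it does not decide Perelman's conjecture. It shows that any counterexample to that conjecture is an actual singularity. If the profile announced by Alpöge and Buckmaster satisfies (1.1), for instance because it has the decay (1.2), then all four statements of Theorem 2 and the conclusion of Theorem 3 hold. Nothing is claimed about Type II singularities, boundary singularities, or $p=\infty$.

**Method.** Localizing a self-similar solution by adjusting finitely many unstable modes is a known idea; see [CRS], and [JS, ABC] for related gluing of forward solutions. A nonperiodic solution need not have an exponential dichotomy, so ergodic theory is needed, as in the stable manifold theory of Pesin and Ruelle [R]. Lemma 3.1 gives a direct substitute for a dichotomy. Its proof uses volumes, in the spirit of Lyapunov's regularity criterion and of linear prediction theory.

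## 2. Preliminaries

The kernel $K_t$ of $e^{t\Delta}\mathbb P\operatorname{div}$ on $\mathbb R^3$ satisfies

$$|\nabla^k\partial_t^lK_t(x)|\le C_{k,l}(|x|+\sqrt t)^{-4-k-2l}. \tag{2.1}$$

For $1<q_1\le q_2<\infty$, $\kappa=\frac32(\frac1{q_1}-\frac1{q_2})$ and $0<t\le1$, the Stokes semigroup satisfies (see [G])

$$\|S_D(t)a\|_{L^{q_2}}\le Ct^{-\kappa}\|a\|_{L^{q_1}},\qquad \|S_D(t)\mathbb P\operatorname{div}F\|_{L^{q_2}}\le Ct^{-\frac12-\kappa}\|F\|_{L^{q_1}}. \tag{2.2}$$

By scaling, the same constants work on $D_\rho=(D-x_0)/\rho$ for $\rho\le1$. For $-1<t<0$ set

$$\mathsf S_\rho a(t)=S_{D_\rho}(t+1)a,\qquad \mathcal B_\rho F(t)=\int_{-1}^tS_{D_\rho}(t-s)\mathbb P\operatorname{div}\big(F(s)|_{D_\rho}\big)\,ds .$$

We omit the subscript for $\mathbb R^3$.

Let $Y_\gamma$ be the space of fields on $\mathbb R^3\times(-1,0)$, not necessarily divergence-free, with finite norm

$$\|v\|_\gamma=\operatorname*{ess\,sup}_{-1<t<0}|t|^{\beta-\gamma}\|v(t)\|_{L^p}.$$

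For $\gamma<\beta$ we have $\int_{-\infty}^t(t-s)^{\beta-1}|s|^{\gamma-2\beta}ds=C|t|^{\gamma-\beta}$. Hence (2.2) gives, uniformly in $\rho$,

$$\|\mathcal B_\rho(v\otimes v')\|_{\gamma+\gamma'}\le C\|v\|_\gamma\|v'\|_{\gamma'}\qquad(\gamma,\gamma'\ge0,\ \gamma+\gamma'<\beta). \tag{2.3}$$

If $\chi\ge0$ is Lipschitz, then $\chi(x)\le\chi(y)+\|\nabla\chi\|_\infty|x-y|$. Together with (2.1) and Young's inequality, this gives

$$\|\chi\,(K_\tau*F)\|_{L^p}\le C\tau^{-1/2}\|\chi F\|_{L^p}+C\|\nabla\chi\|_\infty\,\tau^{-3/(2p)}\|F\|_{L^{p/2}}. \tag{2.4}$$

Let $u\in\mathcal A_M$. Since $p>6$, Duhamel's formula on $[2t,t]$ gives $|u|\le C(M)|t|^{-1/2}$. The regularity theory of bounded mild solutions [KNSS, §4] then bounds all derivatives of $u$, uniformly on compact time intervals. By Arzelà–Ascoli, Fatou's lemma and dominated convergence, $\mathcal A_M$ is a compact metrizable space.

We also use the small-data bound. There is $\varepsilon_0>0$ such that, for $\varepsilon\le\varepsilon_0$,

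$$\|u(-1)\|_{L^\infty}\le\varepsilon\quad\Longrightarrow\quad\|u(t)\|_{L^\infty}\le2\varepsilon\ \text{ on }[-1,0). \tag{2.5}$$

**Lemma 2.1.** *For $0<\varepsilon\le\varepsilon_0$ there is $R=R(\varepsilon,M)$ with the following property. If $u\in\mathcal A_M$ and $|u(\cdot,-1)|\le\varepsilon$ on $B_{2R}(x_0)$, then $\sqrt{|t|}\,|u|\le3\varepsilon$ on $B_{R/2}(x_0)\times[-1,0)$.*

*Proof.* There is $R$ such that $|u(\cdot,-1)|\le\varepsilon$ on $B_R(x)$ implies $|u(x,t)|\le3\varepsilon$ for $-1\le t\le-\frac1{16}$. Otherwise a limit of translates would violate (2.5).

Put $t_k=-16^{-k}$ and $R_k=2R-R\sum_{j<k}4^{-j}>R/2$. Suppose $\sqrt{|t_k|}\,|u(t_k)|\le\varepsilon$ on $B_{R_k}(x_0)$. By the first step, rescaled, $|u|\le3\varepsilon4^k$ on $B_{R_{k+1}}(x_0)\times[t_k,t_{k+1}]$. This gives the claimed bound on that time interval and the inductive hypothesis for $k+1$. ∎

**Lemma 2.2.** *If $\mathcal A_M\ne\{0\}$, there is a $\sigma$-invariant probability measure on $\mathcal A_M\setminus\{0\}$.*

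*Proof.* As in [AB], we zoom out. Let $u\neq0$, and suppose $\sigma^{-n}u\to0$ along a subsequence. Lemma 2.1 then gives $m:=\sup\sqrt{|t|}\,|u|\le\varepsilon_0$. Applying (2.5), rescaled, between the times $16t$ and $t$ gives $m\le m/2$. This contradicts $u\ne0$.

So the limit points of $\sigma^{-n}u$ form a nonempty compact invariant set that does not contain $0$. Apply the Krylov–Bogolyubov theorem. ∎

**Lemma 2.3.** *For $u\in\mathcal A_M$, $\|u\mathbf 1_{|x|>R}\|_{2\lambda}\to0$ as $R\to\infty$.*

*Proof.* Fix a small $\varepsilon$. The field $u(-1)$ is Lipschitz and in $L^p$, so it vanishes at infinity. By Lemma 2.1, for large $R$ we have $\sqrt{|t|}\,|u|\le3\varepsilon$ when $|x|\ge R$ and $-1\le t<0$.

Let $\chi$ vanish on $B_R$, equal 1 outside $B_{2R}$, and satisfy $|\nabla\chi|\le1/R$. By (2.4), $y(t)=\|\chi u(t)\|_{L^p}$ obeys

$$y(t)\le\|\chi e^{(t+1)\Delta}u(-1)\|_{L^p}+C\varepsilon\int_{-1}^t\frac{y(s)\,ds}{\sqrt{(t-s)|s|}}+\frac CR\int_{-1}^t(t-s)^{-\frac3{2p}}|s|^{-2\beta}ds .$$

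Since $\frac3{2p}+2\beta<1$, the last integral is bounded. So the first and last terms tend to zero uniformly in $t$ as $R\to\infty$. The middle term is at most

$$C\varepsilon|t|^{2\lambda-\beta}\sup_{s\le t}|s|^{\beta-2\lambda}y(s).$$

Absorb it on $[-1,t_1]$ and let $t_1\to0$. ∎

## 3. Solving a stationary linear recursion

**Lemma 3.1.** *Let $\sigma$ be an invertible measure-preserving map of a probability space $(\Omega,\mu)$. Let $X$ be a Banach space with a dense subspace $X_0$. Suppose*

$$A(\omega)=N(\omega)+J(\omega)H(\omega),$$

*where $\|N(\omega)\|\le\theta<1$, and $H(\omega):X\to\mathbb R^d$ and $J(\omega):\mathbb R^d\to X$ are uniformly bounded. Write $A_n=A(\sigma^n\omega)$, and similarly for $N,J,H$. Put $N_{n,j}=N_{n-1}\cdots N_j$ and $N_{n,n}=I$. Assume the matrices $H_nN_{n,j+1}J_j$, $j<n$, are measurable in $\omega$.*

*Then for almost every $\omega$ and every $\kappa>0$ there are a finite-dimensional space $E\subset X_0$ and a linear map $(b_n)_{n\ge0}\mapsto(a_n)_{n\ge0}$ such that*

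$$a_0\in b_0+E,\qquad a_{n+1}=A_na_n+b_{n+1},\qquad \sup_n\|a_n\|\le C\sup_ne^{\kappa n}\|b_n\|.$$

*Proof.* **Step 1: reduction.** Write $\|b\|=\sup e^{\kappa n}\|b_n\|$. For $z\in\ell^2(\mathbb Z;\mathbb R^d)$ put

$$a_n=\sum_{j=0}^nN_{n,j}b_j+\sum_{j=-\infty}^{n-1}N_{n,j+1}J_jz_j. \tag{3.1}$$

Then $a_{n+1}=N_na_n+J_nz_n+b_{n+1}$ and $\sup\|a_n\|\le C(\|b\|+\|z\|_{\ell^2})$. The desired recursion holds if $z_n=H_na_n$ for $n\ge0$, that is, if

$$z_n-\sum_{j<n}H_nN_{n,j+1}J_jz_j=g_n:=H_n\sum_{j=0}^nN_{n,j}b_j\qquad(n\ge0). \tag{3.2}$$

Here $|g_n|\le Ce^{-\kappa'n}\|b\|$ for some $\kappa'>0$.

For every $n\in\mathbb Z$, write the $i$-th component of the left side of (3.2) as $\langle\xi_{n,i},z\rangle$. The rows $\xi_{n,i}\in\ell^2$ have norm at most a constant $\Lambda\ge1$. Call $\xi_{n,1},\dots,\xi_{n,d}$ *block $n$*.

**Step 2: volumes.** For finite $I\subset\mathbb Z$, let $V(I)$ be the logarithm of the volume of the parallelepiped spanned by the blocks in $I$, with $V(\emptyset)=0$. Projecting these rows onto the coordinates in $I$ gives a triangular matrix with unit diagonal. Orthogonal projections do not increase volumes, so

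$$0\le V(I)\le d|I|\log\Lambda,\qquad V(I\cup I')\le V(I)+V(I')\quad(I\cap I'=\emptyset).$$

Put $V_n=V([0,n))$. Then $V([j,j+n))=V_n\circ\sigma^j$. By Kingman's subadditive ergodic theorem, $V_n/n$ converges almost everywhere and in $L^1$ to a function $\bar V\ge0$.

The number $\ell_m=V([0,m))-V([1,m))$ is the log-volume of block 0 after projecting orthogonally to blocks $1,\dots,m-1$. It therefore decreases in $m$ to a limit $\ell\le d\log\Lambda$. Since $\int\ell_m=\int V_m-\int V_{m-1}$, monotone convergence and Cesàro summation give

$$\int\ell\,d\mu=\int\bar V\,d\mu\ge0 .$$

So $\ell$ is integrable. Also,

$$\sum_{j<n}\ell\circ\sigma^j=\lim_{m\to\infty}\big(V([0,m))-V([n,m))\big)\le V_n .$$

Thus the Birkhoff average of $\ell$ is at most $\bar V$. The two have the same integral, so they agree almost everywhere. Hence, almost everywhere,

$$\epsilon_n:=V_n-\sum_{j=0}^n\ell\circ\sigma^j=o(n).$$

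**Step 3: a dual system.** Let $m>n\geq0$. Project block $n$ orthogonally to all other blocks in $[0,m)$. The resulting log-volume is

$$V([0,m))-V([0,m)\setminus\{n\})\ \ge\ V([0,m))-V([n+1,m))-V_n\ \ge\ -\epsilon_n .$$

This bound is uniform in $m$. So the distance from $\xi_{n,i}$ to the closed span of all other rows of nonnegative index is at least $\Lambda^{1-d}e^{-\epsilon_n}$. There are therefore vectors $z^{n,i}\in\ell^2$ with

$$\langle\xi_{n',i'},z^{n,i}\rangle=\delta_{nn'}\delta_{ii'}\quad(n,n'\ge0),\qquad\|z^{n,i}\|\le\Lambda^{d-1}e^{\epsilon_n}.$$

The series $z=\sum g_{n,i}z^{n,i}$ converges absolutely, solves (3.2), and satisfies $\|z\|\le C\|b\|$.

**Step 4: the initial value.** We now have a bounded linear solution map with

$$a_0=b_0+\Pi b,\qquad \Pi b=\sum_{j<0}N_{0,j+1}J_jz_j.$$

Its terms have finite rank and geometrically decaying norms. So there is a finite-rank operator $\Pi'$ with range $E\subset X_0$ and $\|\Pi-\Pi'\|\le\frac12$.

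Given $b$, solve $b'+((\Pi-\Pi')b',0,0,\dots)=b$ by a Neumann series. The solution associated with $b'$ satisfies the recursion for $b$, and it has $a_0=b_0+\Pi'b'\in b_0+E$. ∎

## 4. The linearized equation

Put $L_uv=\mathcal B(u\otimes v+v\otimes u)$.

**Proposition 4.1.** *For $\mu$-almost every $u$ there are a finite-dimensional space $E\subset C^\infty_{c,\sigma}(\mathbb R^3)$ and bounded linear maps $\mathcal V:Y_{2\lambda}\to Y_\lambda$ and $\Phi:Y_{2\lambda}\to E$ such that*

$$(I+L_u)\mathcal Vh=h+\mathsf S\Phi h .$$

*Proof.* **Step 1: one scale.** On $I_0=[-1,-r^2]$, all $u\in\mathcal A_M$ are uniformly bounded and uniformly Lipschitz, and

$$\|L_uv(t)\|_{L^p}\le C\int_{-1}^t(t-s)^{-1/2}\big\||u(s)|\,|v(s)|\big\|_{L^p}\,ds. \tag{4.1}$$

So $I+L_u$ is invertible on $C(I_0;L^p)$, by a Volterra series that converges uniformly in $u$.

The operator $\mathcal Ra=rO^{\mathsf T}a(rO\,\cdot)$ has norm $r^{2\beta}$ on $L^p$. On $X=L^p_\sigma(\mathbb R^3)$ define

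$$A(u)a=r^{-2\lambda}\mathcal R\big[(I+L_u)^{-1}\mathsf Sa\big](-r^2)=r^{-2\lambda}\mathcal Re^{(1-r^2)\Delta}a+\mathcal K(u)a,$$

where

$$\mathcal K(u)a=-r^{-2\lambda}\mathcal R\big[(I+L_u)^{-1}L_u\mathsf Sa\big](-r^2).$$

The heat term has norm at most $r^{2(\beta-\lambda)}<1$. The operator $\mathcal K(u)$ maps all of $L^p$ into $X$.

**Step 2: approximation with bounded rank.** Let $1/\delta$ be a large integer. Let $Z$ be the union of the closed unit lattice cubes on which $|u|>\delta$ somewhere during $I_0$. By the Lipschitz bound, each such cube contributes at least $c\delta^{p+4}$ to $\int_{I_0}\|u\|_{L^p}^p\,dt$. So their number is bounded independently of $u$.

Let $Z'$ be the union of the lattice cubes within distance $1/\delta$ of $Z$, and divide it into cubes of side $\delta$. Let $P_ua$ equal the average of $a$ on each small cube, and zero outside $Z'$. Then $P_u$ factors through some $\mathbb R^d$, with $d$ and the norms of both factors bounded independently of $u$.

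Let $b=(I-P_u)a$, so that $\|b\|_{L^p}\le2\|a\|_{L^p}$. For $0<\tau\le1$,

$$\|\mathbf 1_Ze^{\tau\Delta}(\mathbf 1_{\mathbb R^3\setminus Z'}b)\|_{L^p}\le C\delta\|b\|_{L^p},\qquad \|e^{\tau\Delta}(\mathbf 1_{Z'}b)\|_{L^p}\le C\delta\tau^{-1/2}\|b\|_{L^p}.$$

The first estimate is the Gaussian tail bound. The second follows by duality from Poincaré's inequality, because $b$ has mean zero on each small cube. Since $|u|\le\delta$ off $Z$, (4.1) yields $\|\mathcal K(u)(I-P_u)\|\le C\delta$.

For small $\delta$, the operator $A(u)$ thus has the form required in Lemma 3.1, with $JH=\mathcal K(u)P_u$.

The set $Z$ takes countably many values, each on a Borel set of $u$. The map $u\mapsto\mathcal K(u)$ is strongly continuous, by dominated convergence in the Volterra series. This gives the required measurability.

**Step 3: all scales.** Given $h\in Y_{2\lambda}$ and $\phi\in X$, let $\tilde v\in C([-1,0);X)$ solve

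$$(I+L_u)\tilde v=\mathsf S\phi-L_uh .$$

Put $a_n=r^{-2\lambda n}(\sigma^n\tilde v)(-1)$, so that $a_0=\phi$. On $I_0$ we have $\|\sigma^nh(t)\|_{L^p}\le Cr^{4\lambda n}\|h\|_{2\lambda}$. Restarting Duhamel's formula at time $-r^{2n}$ and rescaling gives

$$a_{n+1}=A(\sigma^nu)a_n+b_{n+1},\qquad\|b_{n+1}\|\le Cr^{2\lambda n}\|h\|_{2\lambda}.$$

Here $b_{n+1}$ is linear in $h$ and independent of $\phi$. The same rescaling gives

$$\|\tilde v\|_\lambda\le C\big(\sup_n\|a_n\|+\|h\|_{2\lambda}\big).$$

Apply Lemma 3.1 with $b_0=0$ and $X_0=C^\infty_{c,\sigma}(\mathbb R^3)$. Set $\Phi h=a_0$ and $\mathcal Vh=h+\tilde v$. ∎

## 5. The nonlinear construction

Call $u\in\mathcal A_M\setminus\{0\}$ *good* if it satisfies Proposition 4.1 and $\sigma^{n_k}u\to u$ for some sequence $n_k\to+\infty$. By Poincaré recurrence, $\mu$-almost every $u$ is good. Fix a good $u$.

**Lemma 5.1.** *Fix $D$ and $x_0$. As $\rho\to0$, we have $\|(\mathsf S_\rho-\mathsf S)\phi\|_{2\lambda}\to0$ for each $\phi\in C^\infty_{c,\sigma}(\mathbb R^3)$, and*

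$$\|(\mathcal B_\rho-\mathcal B)(u\otimes v)\|_{2\lambda}+\|(\mathcal B_\rho-\mathcal B)(v\otimes u)\|_{2\lambda}\le o(1)\|v\|_0 .$$

*Proof.* Let $F$ be supported in $B_R$, and suppose $B_{3L}\subset D_\rho$ with $L\ge\max(1,2R)$. We claim that

$$\sup_t\|(\mathcal B_\rho-\mathcal B)F(t)\|_{L^p}\le CL^{-4+3/p}\,m,\qquad m=\int_{-1}^0\|F(s)\|_{L^1}ds. \tag{5.1}$$

By approximation we may assume that $F$ is smooth. The field $W=\mathcal BF$ solves the Stokes system with force $\operatorname{div}F$ and pressure $q=\Delta^{-1}\operatorname{div}\operatorname{div}F$. By (2.1), for $|x|\ge L$,

$$|W|+|\nabla W|\le C|x|^{-4}m,\qquad|\partial_tW|+|x|^{-1}|q|\le C|x|^{-4}\big(m+\|F(t)\|_{L^1}\big).$$

Let $\chi\in C_c^\infty(B_{2L})$ be a cutoff at scale $L$, equal to 1 near $\overline{B_L}$. Put

$$\tilde W=\chi W-\mathrm{Bog}(W\cdot\nabla\chi),$$

where $\mathrm{Bog}$ is Bogovskii's right inverse of the divergence on $\{L<|x|<2L\}$. It satisfies $\|\mathrm{Bog}\,g\|_{L^p}\le CL\|g\|_{L^p}$ and $\|\nabla^2\mathrm{Bog}\,g\|_{L^p}\le C\|\nabla g\|_{L^p}$; see [Ga, §III.3].

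Then $\tilde W$ is divergence-free and compactly supported in $D_\rho$, and $\|\tilde W-W\|_{L^p}\le CL^{-4+3/p}m$. It solves the Stokes system with pressure $\chi q$ and force $\operatorname{div}F+G$, where

$$\|G(t)\|_{L^p}\le CL^{-4+3/p}\big(m+\|F(t)\|_{L^1}\big).$$

Duhamel's formula on $D_\rho$ gives (5.1). The same argument with $W=\mathsf S\phi$ proves the first assertion.

For the second, split $u$ at $|x|=R$. By (2.3), the outer part contributes at most $C\|u\mathbf 1_{|x|>R}\|_{2\lambda}\|v\|_0$. By (5.1) and $2\beta<1$, the inner part contributes at most $C_RL^{-4+3/p}\|v\|_0$. Let $\rho\to0$, so that we may take $L\to\infty$. Then let $R\to\infty$ and use Lemma 2.3. ∎

**Proposition 5.2.** *For each domain $D$ there are $\delta>0$, $\psi\in C^\infty_{c,\sigma}(\mathbb R^3)$ and a closed ball $\mathcal E\subset E$ with the following property. Let $x_0\in D$ and let $\rho$ be sufficiently small. For every $k$ with $\|k\|_{2\lambda}\le\delta$ there are $\phi(k)\in\mathcal E$, depending continuously on $k$, and a field $w$ such that*

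$$w=\mathsf S_\rho(\psi+\phi(k))+k-\mathcal B_\rho(w\otimes w),\qquad\|w-u\|_\lambda\le1. \tag{5.2}$$

*Proof.* Write $w=u+v$ and use $u=\mathsf Su(-1)-\mathcal B(u\otimes u)$. The equation in (5.2) becomes $(I+L_u)v=\mathsf S\phi+\mathcal H(v,\phi)$, where

$$\begin{aligned}\mathcal H(v,\phi)={}&k+\mathsf S(\psi-u(-1))+(\mathsf S_\rho-\mathsf S)(\psi+\phi)\\&-(\mathcal B_\rho-\mathcal B)(u\otimes u+u\otimes v+v\otimes u)-\mathcal B_\rho(v\otimes v).\end{aligned}$$

By Proposition 4.1, it suffices to find a fixed point of $h\mapsto\mathcal H(\mathcal Vh,\Phi h)$ in $Y_{2\lambda}$.

Consider this map on the ball of radius $\eta\le1$. By (2.3), Lemma 5.1 and $\dim E<\infty$, its values have norm at most

$$\delta+\|\psi-u(-1)\|_{L^p}+o(1)+C\eta^2,$$

and its Lipschitz constant is at most $o(1)+C\eta$. The constant $C$ does not depend on $\psi$, $x_0$ or $\rho$.

Choose $\eta$ with $C\eta\le\frac14$ and $\|\mathcal V\|\eta\le1$. Put $\delta=\eta/4$, and choose $\psi$ with $\|\psi-u(-1)\|_{L^p}\le\eta/4$. For small $\rho$ the map is a contraction of the ball into itself, and its fixed point is Lipschitz in $k$. Take $\mathcal E$ of radius $\|\Phi\|\eta$. ∎

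**Proof of Theorem 1, except its last sentence.** Let $\rho=\sqrt T$. We use the *frame* $(x_0,\rho)$, in which a velocity field $w$ becomes $\rho\,w(x_0+\rho x,\rho^2(1+t))$. This multiplies $L^p$ norms by $\rho^{2\beta}$.

Let $k$ be the Stokes solution with datum $a$ and force $f$, written in this frame. Then $\|k\|_{2\lambda}\le C\rho^{2\beta}\le\delta$ for small $\rho$. In the original variables, Proposition 5.2 gives a mild solution of (NS) in $L^\infty_{\rm loc}([0,T);L^p(D))$ with datum

$$w_0=a+\rho^{-1}(\psi+\phi(k))\Big(\frac{\cdot-x_0}\rho\Big).$$

By uniqueness of mild solutions and Serrin's criterion, this is the strong finite-energy solution. It satisfies (1.3) and (1.4). Its pressure is locally integrable up to time $T$ by [SW].

Work again in the frame. By (1.4),

$$\|\sigma^n(w-u)(t)\|_{L^p}\le r^{2\lambda n}|t|^{\lambda-\beta}\to0 .$$

Hence $\sigma^{n_k}w\to u\ne0$ locally in $L^p$. If $w$ were bounded near $(0,0)$, this limit would be zero. So $(x_0,T)$ is a Type I singular point. ∎

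## 6. Local estimates and the proof of Theorem 2

Write $\tilde{\mathcal B}F(t)=\int_{-\infty}^tK_{t-s}*F(s)\,ds$. After a rescaling, a solution near a Type I singular point has the form

$$w=g-\tilde{\mathcal B}F,\quad|g|\le A,\quad F=w\otimes w\quad\text{on }Q_1,\qquad\|F(t)\|_{L^{p/2}(\mathbb R^3)}\le A|t|^{-2\beta}. \tag{6.1}$$

To see this, rescale so that the hypotheses hold on $Q_2$, and take $F=\mathbf 1_{Q_2}w\otimes w$. Then $g=w+\tilde{\mathcal B}F$ solves the linear Stokes system in $Q_2$, with bounded force and with integrable velocity and pressure. Subtract the whole-space solution with force $f\mathbf 1_{Q_2}$, which is bounded. The remaining pressure is harmonic, so its gradient is locally in $L^1_tL^\infty_x$. Interior estimates for the heat equation now bound $g$ on $Q_1$.

The form (6.1) is preserved, with the same $A$, when we zoom into a subcylinder with top time $0$. Since $\|K_\tau\|_{L^{(p/2)'}}=C\tau^{-1/2-3/p}$, it implies

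$$|w|\le C(A)|t|^{-1/2}\quad\text{on }Q_1. \tag{6.2}$$

**Lemma 6.1.** *If (6.1) holds and $\|\mathbf 1_{Q_1}w\|_\lambda\le A$, then $|w|\le C(A)$ on $Q_{1/2}$.*

*Proof.* For $\varrho'<\varrho\le1$, the part of $F$ outside $Q_\varrho$ contributes a bounded function on $Q_{\varrho'}$, by (2.1) and $2\beta<1$. Apply (2.3) to the part inside.

A first application gives $\mathbf 1_{Q_{7/8}}w\in Y_{2\beta/3}$. A second gives $\mathbf 1_{Q_{3/4}}w\in Y_{\beta-\epsilon}$ for every $\epsilon>0$. Choose $\epsilon$ with $2\epsilon+\frac12+\frac3p<1$. Then $\int_{-1}^t(t-s)^{-1/2-3/p}|s|^{-2\epsilon}ds$ is bounded, so $w$ is bounded on $Q_{1/2}$. ∎

**End of the proof of Theorem 1.** Suppose $u$ satisfies (1.2), and rescale $w$ so that (6.1) holds. For small $x_1\ne0$, zoom in at $x_1$ by the factor $|x_1|/2$. By (1.2) and (1.4), the zoomed field $w'$ satisfies

$$\|w'(t)\|_{L^p(B_1)}\le C+C|t|^{\lambda-\beta},$$

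uniformly in $x_1$. Lemma 6.1 gives $|w(x_1,t)|\le C/|x_1|$ for $|t|<|x_1|^2/16$. For larger $|t|$ use (6.2). ∎

**Proof of Theorem 2.** Lemma 2.2 and Theorem 1 give (1)⇒(4), because (1.3) implies $\|w_0-a\|_{L^2}\le CT^{1/4}$. The implications (4)⇒(3)⇒(2) are immediate.

Suppose that (2) holds and (1) fails. Write the singular solution in the form (6.1). We claim that

$$\sqrt{|t|}\,\|w(t)\|_{L^\infty(B_{3/4})}\to0\qquad(t\to0). \tag{6.3}$$

Otherwise there are $x_k\in B_{3/4}$ and $t_k\to0$ with $\sqrt{|t_k|}\,|w(x_k,t_k)|\ge c>0$. Zoom in at $x_k$ by the factor $\sqrt{|t_k|}$. This gives $w_k=g_k-\tilde{\mathcal B}F_k$ on cylinders exhausting $\mathbb R^3\times(-\infty,0)$, with $g_k\to0$ uniformly.

By (2.1) and (6.1), the fields $\tilde{\mathcal B}F_k$ are locally bounded and equicontinuous. So a subsequence of $w_k$ converges locally uniformly to a field $u_*$ that satisfies (1.1) for some $M$. At each time, $F_k\rightharpoonup u_*\otimes u_*$ weakly in $L^{p/2}$. Hence $u_*=-\tilde{\mathcal B}(u_*\otimes u_*)$, and $u_*\in\mathcal A_M$. But $|u_*(0,-1)|\ge c$, contrary to the failure of (1). This proves (6.3).

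Take a cutoff $\chi$ supported in $B_{3/4}$ and equal to 1 on $B_{1/2}$, and put $y(t)=\|\chi w(t)\|_{L^p}$. Given $\varepsilon>0$, (2.4) and (6.3) provide $t_0<0$ such that

$$y(t)\le C(t_0)+C\varepsilon\int_{t_0}^t\frac{y(s)\,ds}{\sqrt{(t-s)|s|}}\qquad(t_0<t<0).$$

Absorbing the integral as in Lemma 2.3 gives $y(t)\le C|t|^{\lambda-\beta}$. By Lemma 6.1, rescaled, $w$ is bounded near $(0,0)$. This is a contradiction. ∎

## 7. Proof of Theorem 3

After a singularity, a weak solution need not depend continuously on its datum. We therefore choose the parameters using a truncated system, a variant of the one in [CKR]:

$$\partial_tw-\Delta w+\vartheta\operatorname{div}(w\otimes w)+\nabla\pi=f,\qquad\operatorname{div}w=0,\qquad\vartheta=\min\{1,m/\|w\|_{L^6}\}. \tag{7.1}$$

The map $w\mapsto\vartheta\,w\otimes w$ is globally Lipschitz from $L^6$ to $L^3$. So for data in $C^\infty_{c,\sigma}(D)$, system (7.1) has a unique global solution. By (2.2), its value in $L^p$ at a positive time depends continuously on the datum in $L^6$.

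The solution satisfies the energy equality. On a bounded time interval and for bounded energy, Chebyshev's inequality therefore gives

$$|\{t:\vartheta(t)\ne1\}|\le Cm^{-2}. \tag{7.2}$$

**Lemma 7.1.** *Consider a family of strong solutions $W$ of (NS) on $[0,\tau]$, bounded in $L^\infty_t(L^2\cap L^p)$. For each $\eta>0$ there are $\eta'>0$ and $m_0$ with the following property. If $w$ solves (7.1) with $m\ge m_0$ and $\|w(0)-W(0)\|_{L^2}\le\eta'$, then $\|w(\tau)-W(\tau)\|_{L^p}\le\eta$.*

*Proof.* The difference $e=w-W$ satisfies

$$\frac12\frac d{dt}\|e\|_{L^2}^2+\|\nabla e\|_{L^2}^2=\vartheta\int(e\cdot\nabla e)\cdot W-(1-\vartheta)\int(W\cdot\nabla e)\cdot W .$$

Since $W$ is bounded in $L^4\cap L^6$, the right side is at most $\frac12\|\nabla e\|_{L^2}^2+C\|e\|_{L^2}^2+C(1-\vartheta)$. By Grönwall's inequality and (7.2),

$$\int_0^\tau\|e\|_{L^6}^2\,dt\le C(\eta'^2+m^{-2}).$$

So $\|e(t_1)\|_{L^6}$ is as small as we wish at some $t_1<\tau/2$.

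By continuous dependence for (NS) in $L^6$, the solution of (NS) starting from $w(t_1)$ stays close to $W$ in $L^6$ on $[t_1,\tau]$. For large $m$ it also solves (7.1), so it equals $w$. Finally, Duhamel's formula from $t_1$, with (2.2) for $q_1\in\{3,6\}$ and $q_2=p$, shows that $\|e(\tau)\|_{L^p}$ is small. ∎

**Choice of scales.** Take a good $u$, and let $\delta,\psi,\mathcal E$ be given by Proposition 5.2. For parameters $\phi_j\in\mathcal E$ put

$$b_j=\rho_j^{-1}(\psi+\phi_j)\Big(\frac{\cdot-x_j}{\rho_j}\Big),\qquad a_j=a+b_1+\dots+b_j,\qquad T_j=\rho_j^2 .$$

Note that $\|b_j\|_{L^2}\le C\rho_j^{1/2}$. Set $a_0=a$ and $\tau_0=\eta_0'=\varepsilon$. For $j=1,2,\dots$ make the following choices, uniformly over all parameter values.

1. Choose $\rho_j$ so small that:
   - Proposition 5.2 applies in the frame $(x_j,\rho_j)$;
   - $T_j<\tau_{j-1}/2$ and $\|b_j\|_{L^2}\le2^{-j}\min_{i<j}\eta_i'$;
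   - the Stokes solution $k_j^0$ with datum $a_{j-1}$ and force $f$ has $Y_{2\lambda}$ norm at most $\delta/2$ in this frame.

2. Choose $\tau_j\in(0,T_j)$ so that the strong solutions $W_j$ of (NS) with data $a_j$ are bounded in $L^2\cap L^p$ on $[0,\tau_j]$.

3. Choose $\eta_j$ so that, whenever $\|e\|_{L^p}\le\eta_j$, the field $\mathbf 1_{t\ge\tau_j}S_D(t-\tau_j)e$ has $Y_{2\lambda}$ norm at most $\delta/2$ in this frame.

4. Let $\eta_j'$ and $m_j$ be given by Lemma 7.1 for the family $W_j$ and the tolerance $\eta_j$.

**Choice of parameters.** Fix $n$ and $m\ge\max(n,m_1,\dots,m_n)$. For $(\phi_1,\dots,\phi_n)\in\mathcal E^n$, let $w$ solve (7.1) with datum $a_n$. Since $\|a_n-a_j\|_{L^2}\le\eta_j'$, the errors $e_j=w(\tau_j)-W_j(\tau_j)$ satisfy $\|e_j\|_{L^p}\le\eta_j$. Hence

$$k_j=k_j^0+\mathbf 1_{t\ge\tau_j}S_D(t-\tau_j)e_j$$

has norm at most $\delta$ in the $j$-th frame. It depends continuously on the parameters.

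Let $\phi^{(j)}$ be the map of Proposition 5.2 in that frame. By Brouwer's theorem, we can choose the parameters so that $\phi_j=\phi^{(j)}(k_j)$ for all $j\le n$.

Let $\tilde w_j$ be the corresponding solution of (5.2), in the original variables. On $[0,\tau_j)$ it solves (NS) with datum $a_j$, so it equals $W_j$. At time $\tau_j$ it jumps by $e_j$, to the value $w(\tau_j)$. On $[\tau_j,T_j)$ it solves (NS) again and satisfies (1.4) with $(x_0,T)=(x_j,T_j)$.

By (1.4) and the energy inequality, $\tilde w_j$ is bounded in $L^6$ on each $[\tau_j,t']$ with $t'<T_j$, uniformly in $n$ and $m$. So for large $m$ it solves (7.1) there, and $w=\tilde w_j$ on $[\tau_j,t']$.

**Passage to the limit.** Let $m\to\infty$. If the sequence $(x_j)$ is finite, take $n$ equal to its length; otherwise let $n\to\infty$ as well. Along a subsequence every $\phi_j$ converges. The data then converge in $L^2$ to some $w_0$ with $\|w_0-a\|_{L^2}\le\varepsilon$. In the finite case, $w_0\in C^\infty_{c,\sigma}(D)$.

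By the energy equality, the Aubin–Lions lemma and (7.2), a further subsequence of the solutions converges to a Leray–Hopf solution of (NS) with datum $w_0$. The convergence is weak in $L^2$ at every time.

By weak lower semicontinuity, the limit satisfies (1.4) on $[\tau_j,T_j)$ for every $j$. It is therefore a strong solution on $(\tau_j,T_j)$. The recurrence argument at the end of Section 5 shows that $(x_j,T_j)$ is a Type I singular point. ∎

## References

[AB] D. Albritton, T. Barker, *On local Type I singularities of the Navier–Stokes equations and Liouville theorems*, J. Math. Fluid Mech. 21 (2019); arXiv:1811.00502.

[ABC] D. Albritton, E. Brué, M. Colombo, *Gluing non-unique Navier–Stokes solutions*, Ann. PDE 9 (2023).

[CKR] T. Caraballo, P. Kloeden, J. Real, *Unique strong solutions and V-attractors of a three dimensional system of globally modified Navier–Stokes equations*, Adv. Nonlinear Stud. 6 (2006).

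[CRS] C. Collot, P. Raphaël, J. Szeftel, *On the stability of type I blow up for the energy supercritical heat equation*, Mem. Amer. Math. Soc. 260 (2019).

[CW] D. Chae, J. Wolf, *Removing discretely self-similar singularities for the 3D Navier–Stokes equations*, Comm. Partial Differential Equations 42 (2017).

[G] Y. Giga, *Solutions for semilinear parabolic equations in $L^p$ and regularity of weak solutions of the Navier–Stokes system*, J. Differential Equations 62 (1986).

[Ga] G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*, 2nd ed., Springer, 2011.

[JS] H. Jia, V. Šverák, *Are the incompressible 3d Navier–Stokes equations locally ill-posed in the natural energy space?*, J. Funct. Anal. 268 (2015).

[KNSS] G. Koch, N. Nadirashvili, G. Seregin, V. Šverák, *Liouville theorems for the Navier–Stokes equations and applications*, Acta Math. 203 (2009).

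[LR] Z. Lei, X. Ren, *A simplified proof of finite-time blowup of Navier–Stokes with smooth forcing*, arXiv:2611.41379.

[NRS] J. Nečas, M. Růžička, V. Šverák, *On Leray's self-similar solutions of the Navier–Stokes equations*, Acta Math. 176 (1996).

[O] OpenAI, *Finite time blowup for Navier–Stokes*, manuscript, September 2026.

[PV] B. Pineau, V. Vicol, *On rotated backwards self-similar solutions of the incompressible 3D Navier–Stokes equations*, arXiv:2607.09619.

[R] D. Ruelle, *Characteristic exponents and invariant manifolds in Hilbert space*, Ann. of Math. 115 (1982).

[SW] H. Sohr, W. von Wahl, *On the regularity of the pressure of weak solutions of Navier–Stokes equations*, Arch. Math. 46 (1986).

[T] T.-P. Tsai, *On Leray's self-similar solutions of the Navier–Stokes equations satisfying local energy estimates*, Arch. Rational Mech. Anal. 143 (1998).
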